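\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\noindent\emph{Proof of Claim.} }{\hfill$\lrcorner$\medskip}
\setenumerate{label=\textit{(\roman*)},itemsep=0pt}

\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\dege}{\mathrm{deg}}
\newcommand{\hv}{\mathrm{hv}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\Sol}{\mathtt{Sol}}
\newcommand{\cmsotwo}{$\mathsf{CMSO}_2$\xspace}
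\newcommand{\wS}{\widehat{S}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Sparse induced subgraphs in $P_t$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $t$, \textsc{Maximum Weight Independent Set} and \textsc{Feedback Vertex Set} can be solved in polynomial time on graphs with no induced path on $t$ vertices. The same holds for every problem that asks for a heaviest induced subgraph of bounded treewidth, or bounded degeneracy, with a property expressible in \cmsotwo. Chudnovsky, McCarty, Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski [SODA 2024] proved this for $t\leq 6$. For every larger $t$, only quasi-polynomial algorithms were known, even for independent sets.

The proof does not use potential maximal cliques. We choose a tree decomposition that depends on the solution, and show that each bag has a superset that contains few solution vertices and is described by a constant number of vertices of the graph.
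\end{abstract}

\section{Introduction}\label{sec:intro}

Many algorithms for \textsc{Maximum Weight Independent Set} (\textsc{MWIS}) in hereditary graph classes descend from the work of Bouchitt\'e and Todinca~\cite{BT} on \emph{potential maximal cliques}. Such an algorithm lists polynomially many candidates for the bags of a tree decomposition, and then runs dynamic programming over the list without knowing the decomposition.

Fomin, Todinca, and Villanger~\cite{FTV} extended this scheme to the following problems. Fix an integer $k$ and a \cmsotwo formula $\phi$ with one free vertex set variable. The input to $(\tw\leq k,\phi)$-\textsc{MWIS} is a graph $G$ with positive vertex weights. The goal is to find sets $X\subseteq\Sol\subseteq V(G)$ such that $G[\Sol]$ has treewidth at most $k$ and satisfies $\phi(X)$, with $X$ as heavy as possible, or to report that there are none. Replacing treewidth by degeneracy or treedepth gives the problems $(\dege\leq k,\phi)$-\textsc{MWIS} and $(\td\leq k,\phi)$-\textsc{MWIS}. Special cases include \textsc{MWIS} itself and, by complementation, \textsc{Feedback Vertex Set} and \textsc{Vertex Planarization}.

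A graph is \emph{$H$-free} if it has no induced subgraph isomorphic to $H$, and $P_t$ is the path on $t$ vertices. The complexity of \textsc{MWIS} in $P_t$-free graphs is a question that goes back to Alekseev~\cite{Alekseev}. Lokshtanov, Vatshelle, and Villanger~\cite{LVV} gave a polynomial-time algorithm for $t=5$, and Grzesik, Klimo\v{s}ov\'a, Pilipczuk, and Pilipczuk~\cite{GKPP} gave one for $t=6$. Abrishami, Chudnovsky, Pilipczuk, Rz\k{a}\.zewski, and Seymour~\cite{ACPRS} observed that a bag may be replaced by a \emph{container}, a superset with no additional solution vertices, and so solved all the problems above for $t=5$. Chudnovsky, McCarty, Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski~\cite{CMPPR} relaxed containers to \emph{carvers} and solved them for $t=6$.

For $t\geq 7$, polynomial-time algorithms have required further assumptions. Chudnovsky, Czy\.zewska, Kluk, Pilipczuk, and Rz\k{a}\.zewski~\cite{CCKPR} handled $P_7$-free graphs of bounded clique number. Hajebi and Spirkl~\cite{HS} proved that $P_t$-free graphs with no large induced biclique have bounded tree-independence number, which makes \textsc{MWIS} tractable there; see also~\cite{CR}. Without such assumptions, the best algorithms were quasi-polynomial. They are due to Gartland and Lokshtanov~\cite{GL} (see also~\cite{PPR}) for \textsc{MWIS}, and to Gartland, Lokshtanov, Pilipczuk, Pilipczuk, and Rz\k{a}\.zewski~\cite{GLPPR} in general. It has been widely expected that polynomial time is achievable for every $t$~\cite{CMPPR,CCKPR}.

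\subsection{Our contribution}

\paragraph{All path lengths.} We confirm this expectation.

\begin{theorem}\label{thm:main}
For all integers $t,k$ and every \cmsotwo formula $\phi$, the problems $(\tw\leq k,\phi)$-\textsc{MWIS} and $(\dege\leq k,\phi)$-\textsc{MWIS} can be solved in polynomial time on $P_t$-free graphs.
\end{theorem}

\textsc{Feedback Vertex Set} is \textsf{NP}-complete on $H$-free graphs whenever $H$ is not a disjoint union of paths (see~\cite{PaPR}). Every disjoint union of paths is an induced subgraph of a path. So, unless $\mathsf{P}=\mathsf{NP}$, Theorem~\ref{thm:main} covers every graph $H$ for which its conclusion can hold on $H$-free graphs.

\begin{corollary}
\textsc{Feedback Vertex Set} on $H$-free graphs is solvable in polynomial time if $H$ is a disjoint union of paths, and is \textsf{NP}-complete otherwise.
\end{corollary}

\paragraph{Containers for one tree decomposition.} We use the dynamic programming of~\cite{CMPPR} unchanged. What is new is the family of sets on which it runs.

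\begin{theorem}\label{thm:containers}
For all $t,d$ there are an integer $K$ and a polynomial-time algorithm that, given a $P_t$-free graph $G$, outputs a family $\mathcal{C}\subseteq 2^{V(G)}$ with the following property. For every $\Sol\subseteq V(G)$ such that $G[\Sol]$ has treedepth at most $d$, there is a tree decomposition of $G$ in which every bag is contained in some $C\in\mathcal{C}$ with $|C\cap\Sol|\leq K$.
\end{theorem}

An example in~\cite{CMPPR} shows that, already for $t=7$, one cannot treat all the potential maximal cliques that are compatible with the solution. Our proof therefore chooses the decomposition. The exponent of the running time is an enormous function of $t$ and $d$, and we do not estimate it.

\subsection{Technical overview}

The algorithm of Theorem~\ref{thm:containers} is simple. It orders the vertices arbitrarily. It then outputs every set that can be built from single vertices and initial segments by a bounded number of Boolean operations, neighborhoods, and selections of connected components. The work lies in showing that this family suffices.

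\paragraph{Choosing the decomposition.} We first prove that every $P_t$-free graph has a tree decomposition in which each bag is covered by a set of bounded independence number and boundedly many common neighborhoods of independent sets of a prescribed size. For graphs with no large induced biclique this is the result of Hajebi and Spirkl mentioned above. We apply it to a supergraph of $G$ in which, roughly, two vertices are joined when they have several common neighbors in the solution. Each bag then consists of a part that is easy to describe and contains few solution vertices, and a \emph{tame} part $\Omega$. Tameness means that, among any pairwise anticomplete subsets of $\Omega$, all but a few are dominated by one small set of vertices outside $\Omega$.

\paragraph{Approximate containers.} Next we describe a superset of a tame set $\Omega$ that meets boundedly many components of $G-\Omega$. Suppose first that $\Omega$ is a clique. Sort the components of $G-\Omega$ by their least vertices, and take $x\in\Omega$ whose first adjacent component $D$ comes as late as possible. The components before $D$ are also components of $G-N[x]$, and they can be recognized there by their least vertices. Their neighborhoods cover $\Omega\setminus N(D)$. This extremal choice is akin to the classical bounds on the number of maximal independent sets in graphs with no large induced matching~\cite{Farber,BY}.

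In general, deleting $N[x]$ does not delete all of $\Omega$. However, the vertices that still have to be deleted are joined to $x$ through a component of $G-\Omega$. We deal with them recursively. The recursion grows an induced path, as in Gy\'arf\'as's argument~\cite{Gyarfas}, so its depth is at most $t$. Vertices that are adjacent to many of the components spoiled along the way are handled by a theorem on majority tournaments~\cite{ABKKW}.

\paragraph{Repairing the errors.} An approximate container of a bag may contain many solution vertices, but nearly all of them lie in a few components. We show that boundedly many further bags cut the graph into components, each of which is avoided, up to a few solution vertices, by some approximate container. Intersecting boundedly many approximate containers then gives the set we need.

\subsection{Organization}
Section~\ref{sec:prelims} collects the definitions and the results that we quote. Section~\ref{sec:cheap} constructs the tree decomposition. Section~\ref{sec:tame} introduces tame sets, and Section~\ref{sec:approx} finds their approximate containers. The solution enters in Section~\ref{sec:align}, and the errors are repaired in Section~\ref{sec:repair}. Section~\ref{sec:wrap} derives the main theorems, and Section~\ref{sec:conclusions} closes with open problems.

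\section{Preliminaries}\label{sec:prelims}

Graphs are finite and simple, and we assume $t\geq 3$. For $X\subseteq V(G)$, the set $N(X)$ consists of the vertices outside $X$ with a neighbor in $X$, and $N[X]=N(X)\cup X$. A vertex is \emph{adjacent to} $X$ if it lies in $N(X)$, and \emph{complete to} $X$ if it is adjacent to every vertex of $X$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. A \emph{connected set} is a nonempty set inducing a connected subgraph. We write $\alpha(X)$ for the independence number of $G[X]$. Subscripts indicate the graph when needed. A quantity is \emph{bounded} if it is at most a function of the numerical parameters of the statement being proved. For the logic \cmsotwo we refer to~\cite[Section~2.1]{CMPPR}.

\subsection{Tree decompositions and treedepth}

A \emph{tree decomposition} $(T,\beta)$ of $G$ assigns a \emph{bag} $\beta(s)\subseteq V(G)$ to each node $s$ of a tree $T$. Every edge must lie in a bag, and the nodes whose bags contain any given vertex must form a nonempty subtree. The nodes whose bags meet a given connected set then also form a subtree. Hence the standard packing-covering duality for subtrees of a tree gives the following.

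\begin{lemma}\label{lem:helly}
Let $(T,\beta)$ be a tree decomposition of $G$, let $\mathcal{A}$ be a family of connected sets, and let $m\geq 1$. Either $\mathcal A$ has $m$ members no two of which meet a common bag (so they are pairwise anticomplete), or the union of fewer than $m$ bags meets every member of $\mathcal A$.
\end{lemma}

Following~\cite{CMPPR}, a \emph{treedepth-$d$ structure} in $G$ is a rooted forest $\T$ on a subset of $V(G)$, with at most $d$ vertices on each root-to-leaf path, in which any two vertices that are adjacent in $G$ are \emph{comparable}, that is, one is an ancestor of the other. Each vertex counts as its own ancestor and descendant. We also write $\T$ for $V(\T)$. A set induces a subgraph of \emph{treedepth} at most $d$ if it is the vertex set of such a structure. We will use two immediate facts. Among any $d+1$ vertices of $\T$, two are incomparable. If $u,u'\in\T$ are incomparable, then each of their common neighbors in $\T$ is an ancestor of both.

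The next theorem is the special case of~\cite[Theorem~3.2]{CMPPR} in which every carver is a superset of its bag.

\begin{theorem}[\cite{CMPPR}]\label{thm:dp}
Fix $d$, $K$ and $\phi$. Suppose we are given a vertex-weighted graph $G$ and a family $\mathcal C\subseteq 2^{V(G)}$ such that, for every treedepth-$d$ structure $\T$ in $G$, there is a tree decomposition of $G$ in which every bag is contained in some $C\in\mathcal C$ with $|C\cap\T|\leq K$. Then $(\td\leq d,\phi)$-\textsc{MWIS} on $G$ can be solved in time polynomial in the size of the input.
\end{theorem}

\begin{theorem}[{see \cite[Theorem~2.2]{CMPPR}}]\label{thm:degtd}
For all $t,k$ there is $d$ such that every $P_t$-free graph of degeneracy at most $k$ has treedepth at most $d$.
\end{theorem}

\subsection{Two combinatorial tools}

\begin{theorem}[Galvin, Rival, and Sands~\cite{GRS}]\label{thm:grs}
For all $t,s$ there is $h$ such that a $P_t$-free graph with no $K_{s,s}$ subgraph has no path on $h$ vertices as a subgraph.
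\end{theorem}

Such a graph has treedepth at most $h$, as witnessed by a depth-first search forest.

\begin{theorem}[Alon, Brightwell, Kierstead, Kostochka, and Winkler~\cite{ABKKW}]\label{thm:majority}
For every $\ell$ there is $f$ with the following property. Given $2\ell+1$ linear orders on a finite set $X$, there is $Z\subseteq X$ with $|Z|\leq f$ such that for every $y\in X\setminus Z$, some $z\in Z$ is above $y$ in at least $\ell+1$ of the orders.
\end{theorem}

\subsection{Describing vertex sets}

We equip $V(G)$ with an arbitrary linear order $<$, which induced subgraphs inherit. For $A,B\subseteq V(G)$, let $\cc(A,B)$ be the union of the components of $G[A]$ that meet $B$.

\begin{definition}
An \emph{expression} is built from the atoms $\emptyset$, $\{v\}$ and $\{u: u<v\}$, for $v\in V(G)$, using the operations $A\cup B$, $A\cap B$, $V(G)\setminus A$, $N(A)$ and $\cc(A,B)$. The \emph{complexity} of a set $X\subseteq V(G)$ is the least number of occurrences of atoms and operations in an expression whose value is $X$.
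\end{definition}

For fixed $K$, all sets of complexity at most $K$ can be listed in polynomial time. If $F$ has bounded complexity in $G$, and $X$ has bounded complexity in $G-F$, then $X$ has bounded complexity in $G$: intersect every subexpression with $V(G)\setminus F$.

\section{Cheap tree decompositions}\label{sec:cheap}

Throughout this section we fix $t$ and an integer $a\geq 2$. All constants may depend on them.

\begin{definition}
A set $X\subseteq V(G)$ is \emph{$k$-cheap} (with parameter $a$) if there are at most $k$ independent sets of size $a$ in $G$ such that the vertices of $X$ that are complete to none of them form a set of independence number at most $k$.
\end{definition}

A subset of a $k$-cheap set is $k$-cheap, and the union of a $k$-cheap and a $k'$-cheap set is $(k+k')$-cheap. A set that is $k$-cheap in an induced subgraph of $G$ is $k$-cheap in $G$. For a set $Z$, let $\hv(Z)$ consist of $Z$ and all vertices that are complete to some independent $a$-subset of $Z$. This set is $|Z|^a$-cheap.

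\begin{theorem}\label{thm:cheap}
There is $k$ such that every $P_t$-free graph has a tree decomposition with $k$-cheap bags.
\end{theorem}

We prove this by induction on the length of the paths that enter a set from its boundary. For disjoint sets $B$ and $C$, we say that $C$ is \emph{$j$-shallow from} $B$ if there is no induced path $b\,c_1\ldots c_j$ with $b\in B$ and $c_1,\ldots,c_j\in C$.

A \emph{partial decomposition} of a set $C$ consists of a family $\cL$ of pairwise anticomplete connected subsets of $C$, called \emph{leftovers}, and a tree decomposition of $G[C\setminus\bigcup\cL]$, such that for every $L\in\cL$ some bag contains $N(L)\cap C$. It is \emph{$k$-cheap} if all its bags are. Suppose that $L$ is a leftover, and that $N[L]\cap C$ has its own partial decomposition, with leftovers inside $L$ and with a bag containing $N(L)\cap C$. Then we can \emph{substitute} it for $L$, by joining the two trees at nodes whose bags contain $N(L)\cap C$.

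\begin{proposition}\label{prop:shallow}
For every $j\geq 1$ there is $k_j$ with the following property. Let $G$ be $P_t$-free, and let $V(G)$ be partitioned into sets $B$ and $C$ so that $C$ is $j$-shallow from $B$. Then $C$ has a $k_j$-cheap partial decomposition in which, for every leftover $L$, the set $N(L)$ is $k_j$-cheap and $L$ is $j$-shallow from $N(L)$.
\end{proposition}

We start with a lemma that holds in every graph. An \emph{independent transversal} of an indexed family of sets is an independent set whose vertices are chosen from members with distinct indices. It need not use all the indices.

\begin{lemma}\label{lem:transversal}
For every $M$ there is $K$ such that if a family $(B_i)_{i\in I}$ of vertex sets has no independent transversal of size $M$, then one $K$-cheap set contains $B_i$ for all but fewer than $M$ indices $i$.
\end{lemma}
\begin{proof}
We choose sets $Z_1,Z_2,\ldots$ greedily. Given $Z_1,\ldots,Z_r$, let $S_r=\hv(Z_1)\cup\dots\cup\hv(Z_r)$. If for some unused index $i$ the set $B_i\setminus S_r$ contains an independent set of size $aM$, call this set $Z_{r+1}$ and mark $i$ as used.

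Suppose that we reach $Z_M$. Each vertex of a later set has fewer than $a$ neighbors in each earlier set. So we can pick pairwise nonadjacent vertices from $Z_M,Z_{M-1},\ldots,Z_1$, in this order, which is a contradiction. Thus the process stops at some $r<M$, and $\alpha(B_i\setminus S_r)<aM$ for every unused $i$. The union of these sets $B_i\setminus S_r$ has independence number less than $aM^2$, as otherwise it would contain an independent transversal of size $M$. Together with $S_r$, it forms the required set.
\end{proof}

In the next two lemmas, we assume that $j\geq2$, that Proposition~\ref{prop:shallow} holds for $j-1$, and that $G,B,C$ satisfy its hypothesis for $j$. The constants do not depend on $G,B,C$.

For distinct nonadjacent $x,y\in B$, an \emph{$x$--$y$ connector} is the interior of an induced path from $x$ to $y$, provided this interior lies in $C$. Its \emph{head} is the neighbor of $x$, and its \emph{tail} is the possibly empty remainder. A family of $x$--$y$ connectors is \emph{spread} if the heads are distinct and pairwise nonadjacent, and the tails are pairwise anticomplete. The following lemma plays the role that a packing-versus-hitting lemma plays in~\cite{HS}.

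\begin{lemma}\label{lem:connectors}
For every $M$ there is $K$ such that the following holds for all distinct nonadjacent $x,y\in B$ and all $D\subseteq C$. Either $D$ contains a spread family of $M$ $x$--$y$ connectors, or some $K$-cheap set meets every $x$--$y$ connector contained in $D$.
\end{lemma}
\begin{proof}
Assume there is no such spread family. Let $B'=D\cap N(x)$ and $C'=D\setminus B'$. Then $C'$ is $(j-1)$-shallow from $B'$, because we can prepend $x$ to any offending path. Take the partial decomposition of $C'$ that Proposition~\ref{prop:shallow} gives for $G[D]$.

Call a connected set $A\subseteq C'$ \emph{relevant} if it contains a neighbor of $y$, and put $B_A=N(A)\cap B'$. Every vertex of $B_A$ is the head of a connector with tail in $A$. So, for a family of pairwise anticomplete relevant sets $A$, the sets $B_A$ have no independent transversal of size $M$. By Lemma~\ref{lem:transversal}, there is a constant $K_0\geq k_{j-1}$ such that
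\begin{equation}\label{eq:joint}
\text{in any such family, all but fewer than $M$ of the sets $B_A$ lie in one $K_0$-cheap set.}
\end{equation}
Call a relevant set $A$ \emph{bad} if $B_A$ is not $K_0$-cheap. By~\eqref{eq:joint}, there are no $M$ pairwise anticomplete bad sets.

Extend the partial decomposition to a tree decomposition of $G[C']$ by attaching a leaf with bag $N[L]\cap C'$ for each leftover $L$. By Lemma~\ref{lem:helly}, fewer than $M$ bags meet all bad sets. No bad set lies inside a leftover, since $K_0\geq k_{j-1}$. Hence a bad set that meets $N[L]\cap C'$ also meets $N(L)\cap C'$, which lies in an original bag. So some $Mk_{j-1}$-cheap set $S_1$ meets all bad sets.

Let $S_2$ be the union of the sets $B_A$ over the relevant components $A$ of $G[C'\setminus S_1]$. None of these components is bad, so $S_2$ is $MK_0$-cheap by~\eqref{eq:joint}. Finally, $S_3=B'\cap N(y)$ satisfies $\alpha(S_3)<M$, since its vertices are connectors with empty tails. A connector in $D$ that avoids $S_1\cup S_3$ has its tail in a relevant component of $G[C'\setminus S_1]$, so its head is in $S_2$. Thus $S_1\cup S_2\cup S_3$ is as required.
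\end{proof}

\begin{lemma}\label{lem:separate}
Let $q=at^3+2$. There is $K'$ such that for every independent set $Z\subseteq B$ of size $q$, there are distinct $x,y\in Z$ and a $K'$-cheap set that meets every $x$--$y$ connector.
\end{lemma}
\begin{proof}
Let $p=\binom q2$ and $M=2atp$. Enumerate the pairs of vertices of $Z$, and let $S_0=\hv(Z)$. For $i=1,\ldots,p$, apply Lemma~\ref{lem:connectors} to the $i$th pair and to $D=C\setminus S_{i-1}$. If it gives a cheap set, then we are done by adding $S_{i-1}$ to this set. Otherwise it gives a spread family $\mathcal P_i$ of size $M$, and we put $S_i=S_{i-1}\cup\hv(\bigcup\mathcal P_i)$. Connectors have fewer than $t$ vertices, so every $S_i$ is $k$-cheap for a bounded $k$.

Suppose that we obtain $\mathcal P_1,\ldots,\mathcal P_p$. A vertex outside $S_i$ has neighbors in fewer than $a$ heads and fewer than $a$ tails of $\mathcal P_i$. So we can choose one connector from each of $\mathcal P_p,\mathcal P_{p-1},\ldots,\mathcal P_1$, in this order, such that they are pairwise anticomplete. Indeed, the connectors already chosen have fewer than $tp$ vertices, and so rule out fewer than $M$ members of the next family.

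Each chosen connector avoids $S_0$, so fewer than $at$ vertices of $Z$ are adjacent to it. Take a uniformly random sequence $x_1,\ldots,x_t$ of distinct vertices of $Z$. For $l\notin\{i,i+1\}$, the vertex $x_l$ is adjacent to the connector chosen for $\{x_i,x_{i+1}\}$ with probability at most $at/(q-2)=1/t^2$. There are fewer than $t^2$ such events, so for some sequence none occurs. Then $x_1,\ldots,x_t$ and the connectors between consecutive vertices form an induced path with more than $t$ vertices, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shallow}]
If $j=1$, then $B$ and $C$ are anticomplete. We take one empty bag, with the components of $G[C]$ as leftovers. Now let $j\geq 2$, and let $q$ and $K'$ be as in Lemma~\ref{lem:separate}.

For $D\subseteq C$, write $\partial D=N(D)\cap C$. Call a connected set $D\subseteq C$ \emph{admissible} if $\partial D$ is $k_{j-1}$-cheap and $D$ is $(j-1)$-shallow from $\partial D$. Call it \emph{final} if, in addition, $\alpha(N(D)\cap B)<q$. We prove the following by induction on $|D|$.
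\begin{quote}
For every admissible $D$, the set $D\cup\partial D$ has a $(2k_{j-1}+K')$-cheap partial decomposition in which some bag contains $\partial D$ and all leftovers are final subsets of $D$.
\end{quote}
The components of $G[C]$ are admissible. Also, a final set $L$ is $j$-shallow from $N(L)$, and $N(L)$ is $(k_{j-1}+q)$-cheap. So this statement implies the proposition with $k_j=2k_{j-1}+K'+q$.

If $D$ is final, take the single bag $\partial D$ and the leftover $D$. Otherwise, apply Lemma~\ref{lem:separate} to an independent $q$-subset of $N(D)\cap B$. We get $x,y\in N(D)\cap B$ and a $K'$-cheap set $S\subseteq D$ that separates $x$ from $y$ in $G[D\cup\{x,y\}]$. Take $S$ to be inclusion-wise minimal. It is nonempty, since $D$ is connected.

We claim that $D\setminus S$ is $(j-1)$-shallow from $S$. Suppose that $v\,c_1\ldots c_{j-1}$ is an induced path with $v\in S$ and all $c_i\in D\setminus S$. Let $A_x$ and $A_y$ be the components of $G[(D\setminus S)\cup\{x,y\}]$ containing $x$ and $y$. By minimality of $S$, the vertex $v$ is adjacent to both. The path $c_1\ldots c_{j-1}$ is anticomplete to one of them, say $A_x$. A shortest path from $x$ to $v$ through $A_x$, followed by $c_1\ldots c_{j-1}$, contradicts the assumption that $C$ is $j$-shallow from $B$.

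Thus $D\setminus S$ is $(j-1)$-shallow from $B'=\partial D\cup S$. Apply the proposition for $j-1$ to $G[D\cup\partial D]$ with this partition, and add $B'$ to every bag. This gives a $(2k_{j-1}+K')$-cheap partial decomposition of $D\cup\partial D$. The neighborhood of a leftover $L$ in $G[D\cup\partial D]$ is $\partial L$, so $L$ is admissible. It is also smaller than $D$. Substituting for every leftover the partial decomposition given by induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cheap}]
We show by induction on $|D|$ that if $D$ is connected and $N(D)$ is $k_t$-cheap, then $G[N[D]]$ has a tree decomposition with $(2k_t+1)$-cheap bags, one of which contains $N(D)$. The theorem follows by applying this to the components of $G$.

Pick $v\in D$, and let $B=N(D)\cup\{v\}$ and $C=D\setminus\{v\}$. As $G$ is $P_t$-free, $C$ is $t$-shallow from $B$. Apply Proposition~\ref{prop:shallow} to $G[N[D]]$ and add $B$ to every bag. Each leftover is smaller than $D$ and has a $k_t$-cheap neighborhood, so we can substitute for it a decomposition given by induction.
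\end{proof}

\section{Tame sets}\label{sec:tame}

\begin{definition}
A set $\Omega\subseteq V(G)$ is \emph{$b$-tame} if for every $X\subseteq\Omega$ there is $U\subseteq V(G)\setminus\Omega$ with $|U|\leq b$ such that $X\setminus N(U)$ meets at most $b$ components of $G[X]$.
\end{definition}

Our source of tame sets is the next lemma. Its proof combines linear programming duality with sampling, in the spirit of $\varepsilon$-nets~\cite{HW}.

\begin{lemma}\label{lem:tame}
For all $t,d,k$ there is $b$ with the following property. Let $G$ be $P_t$-free, and let $\Omega,\Lambda\subseteq V(G)$ be disjoint, where $\Lambda$ is partitioned into independent sets $\Lambda_1,\ldots,\Lambda_d$. Suppose that among any $k+1$ pairwise nonadjacent vertices of $\Omega$, two have a common neighbor in $\Lambda$. Then $\Omega$ is $b$-tame.
\end{lemma}
\begin{proof}
Fix $X\subseteq\Omega$, and let $\mathcal J$ be the set of components of $G[X]$. Let $M$ be such that every coloring of the edges of $K_M$ with $d+1$ colors has a monochromatic clique of size $\max(k+1,t)$. Let $L=2M^3$.

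\begin{claim}
There is $\nu\colon\Lambda\cup\mathcal J\to\mathbb R_{\geq0}$ of total weight at most $L$ such that $\nu(N(x)\cap\Lambda)+\nu(J)\geq1$ whenever $x\in J\in\mathcal J$.
\end{claim}
\begin{claimproof}
Otherwise, by duality, there is a probability distribution on $X$ under which every $J\in\mathcal J$, and every set $N(u)\cap X$ with $u\in\Lambda$, has probability at most $1/L$. For every two vertices $x,y\in X$ with a common neighbor in $\Lambda$, fix one such neighbor $u(x,y)$. Sample $x_1,\ldots,x_M$ independently. Two given samples lie in the same component with probability at most $1/L$. For distinct $i,j,l$, the probability that $u(x_i,x_j)$ exists and is adjacent to $x_l$ is also at most $1/L$. So in some outcome none of these events occurs. The samples are then distinct and pairwise nonadjacent.

Give the pair $\{i,j\}$ color $h$ if $u(x_i,x_j)\in\Lambda_h$, and color $0$ if $u(x_i,x_j)$ does not exist. There is a monochromatic clique of size $\max(k+1,t)$, and by the hypothesis its color is not $0$. After renumbering, $x_1,u(x_1,x_2),x_2,u(x_2,x_3),\ldots,x_t$ is an induced path, a contradiction.
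\end{claimproof}

Discard the at most $2L$ components $J$ with $\nu(J)\geq1/2$. The remaining vertices of $X$ can be split into sets $X_1,\ldots,X_d$ so that $\nu(N(x)\cap\Lambda_h)\geq1/(2d)$ for all $x\in X_h$. Let $\varepsilon=1/(2dL)$, $s=\lceil4t/\varepsilon^2\rceil+1$ and $b'=\lceil2t/\varepsilon^2\rceil$. The lemma follows, with $b=ds+db'+2L$, from the next claim.

\begin{claim}
For every $h$ there is $U\subseteq\Lambda_h$ with $|U|\leq s$ such that $X_h\setminus N(U)$ meets fewer than $b'$ members of $\mathcal J$.
\end{claim}
\begin{claimproof}
Suppose not. Sample $u_1,\ldots,u_s\in\Lambda_h$ independently, with probabilities proportional to $\nu$. Each $x\in X_h$ is adjacent to a given sample with probability at least $\varepsilon$. A \emph{witness} for a pair $\{i,j\}$ is a vertex of $X_h$ that is adjacent to $u_i$ and $u_j$, and to no $u_l$ with $l\notin\{i,j\}$. Call the pair \emph{rich} if it has witnesses in at least $t$ members of $\mathcal J$.

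Condition on all samples except $u_i$ and $u_j$. By assumption, there are $b'$ vertices of $X_h$, in distinct members of $\mathcal J$, that are adjacent to none of these samples. The fraction of them that are adjacent to both $u_i$ and $u_j$ has expectation at least $\varepsilon^2$. So it is at least $\varepsilon^2/2$ with probability at least $\varepsilon^2/2$, and in that case the pair is rich.

Hence, in some outcome, the graph of rich pairs has average degree at least $(s-1)\varepsilon^2/2\geq2t$. It then contains a path $i_0i_1\ldots i_t$. Choose witnesses $x_1,\ldots,x_t$ for its edges from distinct members of $\mathcal J$. Then $u_{i_0},x_1,u_{i_1},\ldots,x_t,u_{i_t}$ is an induced path, a contradiction.
\end{claimproof}
\end{proof}

We will use tameness through the following covering property.

\begin{lemma}\label{lem:cover}
For all $t,b$ there is $k$ with the following property. Let $\Omega$ be $b$-tame in $G$, let $X\subseteq\Omega$, and let $H$ be a $P_t$-free graph on $X$ that contains $G[X]$ as a subgraph. Then $X$ is covered by
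\begin{enumerate}
\item a set $N_G(U)$, where $U\subseteq V(G)\setminus\Omega$ and $|U|\leq k$;
\item at most $k$ sets $N_H(z)\cap N_H(z')$, where $z,z'\in X$ are distinct and nonadjacent in $H$; and
\item a set $X_0\subseteq X$ with $\alpha_H(X_0)\leq k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a subset of $X$ \emph{dominated} if it lies in $N_G(U)$ for some $U\subseteq V(G)\setminus\Omega$ with $|U|\leq b$. Consider any family of subsets of $X$ that are pairwise anticomplete in $H$. Applying tameness to their union shows that all but at most $b$ of them lie in a single dominated set.

Take a tree decomposition of $H$ from Theorem~\ref{thm:cheap}, with $a=2$. By Lemma~\ref{lem:helly}, there is a union $Y$ of at most $b$ bags that meets every set that is connected in $H$ and not dominated. The set $Y$ is covered by sets as in \textit{(ii)} and \textit{(iii)}. Every component of $H-Y$ is dominated, and all but at most $b$ of them lie in a single dominated set. So $X\setminus Y$ is covered as in \textit{(i)}, with $|U|\leq b+b^2$.
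\end{proof}

\section{Approximate containers for tame sets}\label{sec:approx}

\begin{theorem}\label{thm:approx}
For all $t,b$ there is $c$ with the following property. If $\Omega$ is a $b$-tame set in a $P_t$-free graph $G$, then there is a set $S\supseteq\Omega$ of complexity at most $c$ that meets at most $c$ components of $G-\Omega$.
\end{theorem}
\begin{proof}
We call the components of $G-\Omega$ \emph{pieces}, and write $r(D)$ for the least vertex of a piece $D$. A \emph{stem} is an induced path, listed from one end to the other, that is empty or has its last vertex in $\Omega$. For a stem $Q$ we make two definitions.
\begin{itemize}
\item The \emph{core} $D^Q$ of a piece $D$ is the component of $G[D\setminus N[Q]]$ that contains $r(D)$. It is empty if $r(D)\in N[Q]$.
\item A vertex $x\in\Omega\setminus N[Q]$ is a \emph{target} of $Q$ if $Q$ can be extended to a stem $Q_x$ that ends at $x$ and has no other new vertex in $\Omega$. We fix one such $Q_x$.
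\end{itemize}
For the empty stem, the cores are the pieces and the set of targets is $\Omega$. So the theorem is the case $j=t$ of the following statement, which we prove by induction on $j$.
\begin{quote}
There is $c_j=c_j(t,b)$ such that, for every stem $Q$ with at least $t-j$ vertices, some set of complexity at most $c_j$ contains all targets of $Q$ and meets at most $c_j$ of the cores $D^Q$.
\end{quote}
For $j=0$ there is no such stem. Let $j\geq1$ and fix $Q$. Let $X$ be its set of targets. From now on we write $D^*=D^Q$, and ``core'' refers to $Q$.

For $x\in X$, let $S_x$ be the set that the induction hypothesis gives for $Q_x$, and put
\[ \wS_x=S_x\cup N[Q_x]. \]
This set has bounded complexity. Let $\cL_x$ be the set of pieces $D$ such that $D$ meets $Q_x\setminus Q$ or $D^{Q_x}$ meets $S_x$. The new vertices of $Q_x$ other than $x$ lie in a single piece, so $|\cL_x|\leq\ell$, where $\ell=c_{j-1}+1$.

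\begin{claim}\label{cl:basic}
Let $x\in X$, and let $D\notin\cL_x$ be a piece.
\begin{enumerate}
\item Every connected subset of $D^*$ that contains $r(D)$ and no neighbor of $x$ is disjoint from $\wS_x$. In particular, if $x\notin N(D^*)$, then $D^*\cap\wS_x=\emptyset$.
\item If $x\in N(D^*)$, then $N(D^*)\subseteq\wS_x$. Hence every component of $G-\wS_x$ is contained in $D^*$ or anticomplete to $D^*$.
\end{enumerate}
\end{claim}
\begin{claimproof}
The core $D^*$ is anticomplete to $Q$. It is also anticomplete to the new vertices of $Q_x$ other than $x$, since these lie in another piece. So a set as in \textit{(i)} avoids $N[Q_x]$. It therefore lies in $D^{Q_x}$, which avoids $S_x$.

For \textit{(ii)}, let $y\in N(D^*)\setminus N[Q_x]$. Since $D^*$ is a component of $G[D\setminus N[Q]]$, we have $y\in\Omega$. Appending to $Q_x$ a shortest path from $x$ to $y$ through $D^*$ gives an induced path. So $y$ is a target of $Q_x$, and $y\in S_x$.
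\end{claimproof}

The next claim covers all targets except those adjacent to a few cores, which we can require to be new. Its bound does not depend on $\cL$.

\begin{claim}\label{cl:round}
There is $c'=c'(t,b,j)$ with the following property. For every set $\cL$ of pieces, there are a set $S$ of complexity at most $c'$ and a set $\cL'$ of at most $c'$ pieces outside $\cL$ such that
\begin{enumerate}
\item $S$ meets only cores of pieces in $\cL\cup\cL'$, and
\item every vertex of $X\setminus S$ is adjacent to the core of a piece in $\cL'$.
\end{enumerate}
\end{claim}
\begin{claimproof}
Call the pieces outside $\cL$, and their cores, \emph{active}. Let $H$ be the graph on $X$ in which two vertices are adjacent if they are adjacent in $G$ or are both adjacent to the same active core. This graph is $P_t$-free. Indeed, given an induced path of $H$, replace each edge that is not in $G$ by a shortest path through a corresponding active core. That core is adjacent to no other vertex of the path, so the result is an induced path of $G$.

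Apply Lemma~\ref{lem:cover} to $H$, obtaining $U$, a list of pairs $z,z'$, and $X_0$. For $y\in X$ define
\[ \tau(y)=\min\{r(D): D\text{ is active and }y\in N(D^*)\}, \]
where the minimum of the empty set is $\infty$. Choose $x_1,x_2,\ldots\in X_0$ for as long as possible, with $x_i$ maximizing $\tau$ on $X_0\setminus N_H[\{x_1,\ldots,x_{i-1}\}]$. These vertices are independent in $H$, so their number is bounded. Every $y\in X_0$ lies in $N_H[x_i]$ for some $i$ with $\tau(y)\leq\tau(x_i)$.

Call the vertices $x_i$ and the vertices of the pairs $z,z'$ \emph{selected}. Let $\cL'$ consist of the active pieces $D$ such that $D$ meets $U$, or $D\in\cL_x$ for a selected $x$, or $r(D)=\tau(x_i)$ for some $i$. Call the pieces outside $\cL\cup\cL'$, and their cores, \emph{protected}. Let $X'$ be the set of targets that are adjacent to no core of a piece in $\cL'$. We need a set $S$ that contains $X'$ and avoids the protected cores. Observe that
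\begin{equation}\label{eq:selected}
X'\cap N_H[x]\subseteq\wS_x\quad\text{for every selected }x.
\end{equation}
Indeed, a vertex of $X'\cap N_H[x]$ either lies in $N_G[x]$, or shares a protected core with $x$, and then Claim~\ref{cl:basic}\textit{(ii)} applies. We let $S$ be the union of the following sets.

First, we take $N(U)$. Since $U\cap\Omega=\emptyset$, it meets only pieces that meet $U$.

Second, for each pair $z,z'$ we take $\wS_z\cap\wS_{z'}$. By~\eqref{eq:selected}, it contains $X'\cap N_H(z)\cap N_H(z')$. As $z$ and $z'$ are nonadjacent in $H$, no protected core is adjacent to both. So this set avoids the protected cores by Claim~\ref{cl:basic}\textit{(i)}.

Third, for each $x=x_i$ we take a set that contains every $y\in X'\cap N_H[x]$ with $\tau(y)\leq\tau(x)$. If $\tau(x)=\infty$, we take $\wS_x$, which works by~\eqref{eq:selected} and Claim~\ref{cl:basic}\textit{(i)}. Otherwise we take $N(P)$, where
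\[ P=\cc\bigl(V(G)\setminus\wS_x,\ \{v: v<\tau(x)\}\bigr). \]
Note that $N(P)\subseteq\wS_x$. Let $D^*$ be a protected core. If $x\notin N(D^*)$, then $D^*$ avoids $\wS_x$, and so it avoids $N(P)$. If $x\in N(D^*)$, then $r(D)\geq\tau(x)$, so $D^*$ has no vertex smaller than $\tau(x)$. By Claim~\ref{cl:basic}\textit{(ii)}, $P$ is then anticomplete to $D^*$. Thus $N(P)$ avoids the protected cores.

It remains to show that $N(P)$ contains each $y\in X'\cap N_H[x]$ with $\tau(y)\leq\tau(x)$. Let $D$ be the piece with $r(D)=\tau(y)$. It is protected because $y\in X'$, and therefore $r(D)<\tau(x)$. Hence $x\notin N(D^*)$, so $D^*$ avoids $\wS_x$, and so $D^*\subseteq P$. The vertex $y$ is adjacent to $D^*$, and it lies outside $P$ by~\eqref{eq:selected}. Thus $y\in N(P)$.

These sets cover $X'$. Their number and their complexities are bounded, and so is $|\cL'|$.
\end{claimproof}

Let $m=2\ell+1$. Targets that are adjacent to $m$ given cores can be covered without spoiling any other core.

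\begin{claim}\label{cl:giants}
Let $D_1,\ldots,D_m$ be distinct pieces, and let $Y$ be the set of targets adjacent to all of $D_1^*,\ldots,D_m^*$. Then there is a set $S$ of bounded complexity with $Y\subseteq S\subseteq\Omega\cup D_1\cup\dots\cup D_m$.
\end{claim}
\begin{claimproof}
We may assume $Y\neq\emptyset$. List the vertices of $D_i^*$ as $v_{i,1}=r(D_i),v_{i,2},\ldots$ so that every initial segment is connected. For $y\in Y$, let $\tau_i(y)$ be the least $p$ such that $y$ is adjacent to $v_{i,p}$. Order $Y$ by $\tau_i$, breaking ties arbitrarily. Theorem~\ref{thm:majority}, applied to these $m$ orders, gives a set $Z\subseteq Y$ of bounded size such that for every $y\in Y$, some $z\in Z$ satisfies $\tau_i(y)\leq\tau_i(z)$ for at least $\ell+1$ indices $i$.

Let $S$ be the union, over all $z\in Z$ and all $i$ with $D_i\notin\cL_z$, of the sets
\[ N(v_{i,\tau_i(z)})\cup N(P_{z,i}),\qquad\text{where }P_{z,i}=\cc\bigl(V(G)\setminus\wS_z,\{r(D_i)\}\bigr). \]
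By Claim~\ref{cl:basic}\textit{(ii)} we have $P_{z,i}\subseteq D_i^*$, so $S\subseteq\Omega\cup D_1\cup\dots\cup D_m$.

Let $y\in Y$. Since $|\cL_z|\leq\ell$ for all $z$, there are $z\in Z$ and $i$ with $D_i\notin\cL_z$ and $\tau_i(y)\leq\tau_i(z)$. If equality holds, then $y\in N(v_{i,\tau_i(z)})$. Otherwise $\{v_{i,1},\ldots,v_{i,\tau_i(y)}\}$ contains no neighbor of $z$, so it lies in $P_{z,i}$ by Claim~\ref{cl:basic}\textit{(i)}. Then $y\in N(P_{z,i})$.
\end{claimproof}

Now apply Claim~\ref{cl:round} $m$ times, starting with $\cL=\emptyset$ and replacing $\cL$ by $\cL\cup\cL'$ after each application. We end with a set $\cL$ of at most $mc'$ pieces, and with $m$ sets that meet only cores of pieces in $\cL$. A target outside these $m$ sets is adjacent to the cores of at least $m$ pieces in $\cL$. Add the sets given by Claim~\ref{cl:giants} for all $m$-subsets of $\cL$. The union contains $X$, has bounded complexity, and meets only cores of pieces in $\cL$. This completes the induction.
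\end{proof}

\section{Aligning the decomposition with a treedepth structure}\label{sec:align}

In this section and the next, $G$ is a $P_t$-free graph and $\T$ is a treedepth-$d$ structure in $G$. Two vertices of $G$ are \emph{linked} if they have two common neighbors in $\T$ that are incomparable. Let $G^\T$ be obtained from $G$ by joining all linked pairs. Two vertices that are not linked have at most $d$ common neighbors in $\T$. Incomparable vertices of $\T$ are nonadjacent in $G^\T$, since their common neighbors in $\T$ are common ancestors. Thus $\T$ is the union of $d$ independent sets of $G^\T$, one for each depth.

\begin{lemma}\label{lem:link}
There is $a=a(t,d)\geq3$ such that $G^\T$ has no path $v_1\ldots v_a$, induced or not, whose vertex set $P$ induces a triangle-free subgraph of $G^\T$ and a forest in $G$.
\end{lemma}
\begin{proof}
Suppose there is such a path, and let $H=G[P\cup\T]$. As $G^\T[P]$ is triangle-free, two incomparable vertices of $\T$ have at most two common neighbors in $P$.

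We claim that $H$ has no $K_{s,s}$ subgraph for $s=2d+6$. Otherwise, each side has $d+3$ vertices in $P$ or $d+3$ vertices in $\T$. The first cannot hold for both sides, since $G[P]$ is a forest. So one side contains two incomparable vertices of $\T$. These have at most $d$ common neighbors in $\T$ and at most two in $P$, a contradiction. By Theorem~\ref{thm:grs}, $H$ has treedepth at most some $h=h(t,d)$. We show that $a=2(h+1)^{2h}$ is impossible.

Let $R\subseteq V(H)$ with $|R|\leq h$. Call an index $i$ \emph{blocked} if $v_i$ and $v_{i+1}$ do not lie in a common component of $H-R$. In that case, one of them is in $R$, or they have two incomparable common neighbors in $R\cap\T$. So at most $2h+\binom h2<(h+1)^2$ indices are blocked.

For $i=0,\ldots,h$, we find a set $R_i$ of size $i$ and a subpath with at least $a/(h+1)^{2i}$ vertices that lies in a component of $H-R_i$ of treedepth at most $h-i$. For $i=0$, take the whole path. To continue, add to $R_i$ a vertex whose deletion lowers the treedepth of that component. Then cut the subpath at the blocked indices and keep the longest part. This part has at least two vertices, so it lies in one component of $H-R_{i+1}$. For $i=h$ we get a nonempty graph of treedepth $0$, a contradiction.
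\end{proof}

In particular, $G^\T$ is $P_a$-free. From now on, \emph{cheap} means cheap in $G^\T$ with this parameter $a$. Complexity, neighborhoods and components still refer to $G$.

\begin{proposition}\label{prop:cheapapprox}
For every $k$ there is $c=c(t,d,k)$ with the following property. For every $k$-cheap set $Y$, there is a set $S\supseteq Y$ of complexity at most $c$ such that all but at most $c$ vertices of $S\cap\T$ lie in a union of at most $c$ components of $G-Y$.
\end{proposition}
\begin{proof}
Let $Z_1,\ldots,Z_r$, with $r\leq k$, be the independent $a$-sets of $G^\T$ that witness that $Y$ is $k$-cheap. Let $F$ be the union of the sets $N(z)\cap N(z')$ over all distinct $z,z'$ that lie in a common $Z_i$. Such $z,z'$ are not linked, so $|F\cap\T|$ is bounded.

Let $X=Y\setminus F$. Each vertex of $X$ has at most one $G$-neighbor in each $Z_i$. Suppose that $a$ vertices of $X$ are independent in $G^\T$ and are complete to $Z_i$ in $G^\T$. Together with $Z_i$, they induce a complete bipartite graph in $G^\T$ and a forest in $G$, contrary to Lemma~\ref{lem:link}. Hence $\alpha_{G^\T}(X)\leq k'$, where $k'=k+ka$. In particular, $|X\cap\T|\leq dk'$.

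Let $R$ be the set of all ancestors of vertices of $(F\cup X)\cap\T$. Its size is bounded. Let $F'$ be the union of $F$, $R$, and the sets $N(u)\cap N(u')$ over all incomparable $u,u'\in R$. Then $F'$ has bounded complexity. Since $R$ is closed under taking ancestors, $F'\cap\T=R$.

Put $G'=G-F'$, $\Omega=X\setminus F'$ and $\Lambda=\T\setminus R$. Then $\Omega$ and $\Lambda$ are disjoint subsets of $V(G')$. Among any $k'+1$ vertices of $\Omega$ that are pairwise nonadjacent in $G$, two are linked. Their two incomparable common neighbors are not both in $R$, because $\Omega$ avoids $F'$. So they have a common neighbor in $\Lambda$. By Lemma~\ref{lem:tame}, $\Omega$ is $b$-tame in $G'$ for a bounded $b$.

Theorem~\ref{thm:approx} gives a set $S'\supseteq\Omega$ of bounded complexity in $G'$ that meets boundedly many components of $G'-\Omega$. Each of these lies in a component of $G-Y$, since $Y\subseteq F'\cup\Omega$. As $F'\cap\T=R$ and $\Omega\cap\T=\emptyset$, the set $S=F'\cup S'$ is as required.
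\end{proof}

\section{Repairing approximate containers}\label{sec:repair}

We need one more consequence of $P_t$-freeness: given enough sets that are separated in a tree decomposition, two bags suffice to separate many of them from each other.

\begin{lemma}\label{lem:twobags}
For all $t,m$ there is $M$ with the following property. Let $(T,\beta)$ be a tree decomposition of a $P_t$-free graph $G$, and let $\mathcal A$ be a family of $M$ connected sets, no two of which meet a common bag. Then there are nodes $s,s'$, possibly equal, such that $m$ members of $\mathcal A$ are contained in distinct components of $G-(\beta(s)\cup\beta(s'))$.
\end{lemma}
\begin{proof}
For $A\in\mathcal A$, let $T_A$ be the subtree of nodes whose bags meet $A$. These subtrees are pairwise disjoint. We may assume that there is no node $s$ such that $m$ of them lie in distinct components of $T-s$, as otherwise we take $s'=s$.

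Root $T$, and let $f(s)$ be the number of subtrees $T_A$ that consist of proper descendants of $s$. At the root, $f\geq M-1$. If $f(s)>0$, then $s$ has a child $s'$ with $f(s)\geq f(s')\geq f(s)/m-1$. Follow such children from the root until $f$ reaches $0$. For any prescribed $p$, if $M$ is large enough, then this path contains nodes $s_0,\ldots,s_p$, in this order, with $f(s_{i-1})\geq f(s_i)+2$ for all $i$.

For $g<h$, let $W(g,h)$ be the set of vertices that appear only in bags of nodes that are proper descendants of $s_g$ and are not descendants of $s_h$. It is a union of components of $G-(\beta(s_g)\cup\beta(s_h))$. The sets $W(g,h)$ and $W(g',h')$ are anticomplete if $h\leq g'$. At most one subtree $T_A$ contains $s_i$, so for each $i\geq 1$ there is $A_i\in\mathcal A$ with $A_i\subseteq W(i-1,i)$.

Color each quadruple $g<i<j<h$ according to whether $A_i$ and $A_j$ lie in the same component of $G[W(g,h)]$. Let $q=\max(m+2,2t+4)$. If $p$ is large enough, Ramsey's theorem gives indices $i_1<\dots<i_q$ all of whose quadruples have the same color. If the color is ``different components'', then $s=s_{i_1}$ and $s'=s_{i_q}$ are as required.

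Otherwise, for $2\leq l\leq q-2$, let $K_l$ be the component of $G[W(i_{l-1},i_{l+2})]$ that contains $A_{i_l}$ and $A_{i_{l+1}}$. Consecutive sets $K_l$ intersect, while $K_l$ and $K_{l'}$ are anticomplete for $l'\geq l+3$. So their union is connected, and a shortest path in it from $K_2$ to $K_{q-2}$ has at least $(q-4)/2\geq t$ edges. This path is induced, a contradiction.
\end{proof}

\begin{proposition}\label{prop:exact}
For every $k$ there is $K=K(t,d,k)$ with the following property. If $(T,\beta)$ is a tree decomposition of $G$ with $k$-cheap bags, then every bag is contained in a set $S$ of complexity at most $K$ with $|S\cap\T|\leq K$.
\end{proposition}
\begin{proof}
Fix a bag $X$. Let $c_1$ be the constant of Proposition~\ref{prop:cheapapprox} for $3k$-cheap sets. Call a connected set $A\subseteq V(G)\setminus X$ \emph{good} if some set $S\supseteq X$ of complexity at most $c_1$ satisfies $|S\cap A\cap\T|\leq c_1$. Otherwise call it \emph{bad}. Let $M$ be given by Lemma~\ref{lem:twobags} for $m=c_1+1$.

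Suppose there are $M$ bad sets, no two of which meet a common bag. By Lemma~\ref{lem:twobags}, there is a union $Y$ of $X$ and two bags such that $c_1+1$ of these sets lie in distinct components of $G-Y$. Apply Proposition~\ref{prop:cheapapprox} to $Y$. One of these sets avoids the at most $c_1$ exceptional components, so it is good. This is a contradiction.

By Lemma~\ref{lem:helly}, there is therefore a union $Y$ of $X$ and fewer than $M$ bags that meets every bad set. It is $Mk$-cheap. Proposition~\ref{prop:cheapapprox} gives a set $S_0\supseteq Y$ of complexity at most a constant $c_2$, and components $D_1,\ldots,D_r$ of $G-Y$ with $r\leq c_2$, that contain all but at most $c_2$ vertices of $S_0\cap\T$. Each $D_i$ avoids $Y$, so it is good; let $S_i\supseteq X$ witness this. Then $S=S_0\cap S_1\cap\dots\cap S_r$ contains $X$, has bounded complexity, and satisfies $|S\cap\T|\leq c_2+c_1c_2$.
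\end{proof}

\section{Wrap up}\label{sec:wrap}

\begin{proof}[Proof of Theorem~\ref{thm:containers}]
Let $a=a(t,d)$ be given by Lemma~\ref{lem:link}. Let $k$ be given by Theorem~\ref{thm:cheap} for $P_a$-free graphs and parameter $a$, and let $K$ be given by Proposition~\ref{prop:exact} for this $k$. The algorithm orders $V(G)$ arbitrarily and outputs all sets of complexity at most $K$.

Let $\T$ be a treedepth-$d$ structure with vertex set $\Sol$. The graph $G^\T$ is $P_a$-free, so it has a tree decomposition with $k$-cheap bags. This is also a tree decomposition of $G$. By Proposition~\ref{prop:exact}, each of its bags is contained in an output set with at most $K$ vertices of $\Sol$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Degeneracy is at most treewidth, so in both problems every feasible $G[\Sol]$ has treedepth at most the constant $d$ of Theorem~\ref{thm:degtd}. Having treewidth at most $k$ and having degeneracy at most $k$ are both expressible in \cmsotwo (see~\cite{CMPPR}). Adding the relevant condition to $\phi$ turns each problem into $(\td\leq d,\phi')$-\textsc{MWIS} for some $\phi'$. This is solved by Theorem~\ref{thm:dp}, using the family from Theorem~\ref{thm:containers}.
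\end{proof}

\section{Conclusions}\label{sec:conclusions}

Theorem~\ref{thm:containers} also shows that $P_t$-free graphs have the clique--stable set separation property, which was studied by Bousquet, Lagoutte, and Thomass\'e~\cite{BLT}.

\begin{corollary}
For fixed $t$, every $P_t$-free graph has a family of polynomially many vertex sets such that, for every clique $Q$ and every independent set $I$ disjoint from $Q$, some member contains $Q$ and avoids $I$.
\end{corollary}
\begin{proof}
Take the family $\mathcal C$ of Theorem~\ref{thm:containers} for $d=1$, and delete at most $K$ vertices from each member in all possible ways. This works because $I$ has treedepth at most $1$ and $Q$ lies in a bag of every tree decomposition.
\end{proof}

The quasi-polynomial algorithm of~\cite{GLPPR} applies more generally to graphs with no long induced cycle. Our proof does not, because the inductions in Sections~\ref{sec:cheap} and~\ref{sec:approx} terminate only when induced paths are short. We leave open whether Theorem~\ref{thm:main} extends to that class. The complexity of \textsc{MWIS} in graphs excluding a general subdivided claw also remains open; see~\cite{CR}.

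\end{document}
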